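\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\tM}{\widetilde M}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\supp}{supp}

\title{Widths of surfaces without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We express every Almgren--Pitts width of a closed orientable surface without conjugate points, and in particular of a hyperbolic one, by a finite combinatorial formula in the marked length spectrum. For an arbitrary metric on a closed orientable surface of positive genus, the same formula bounds every width from below. It gives all the widths exactly if and only if there are no conjugate points. This extends Sun's formula for flat tori.
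\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Suppose that we paint a white surface black, a little at a time. However we proceed, the edge of the painted region is long at some moment. Asking how long it must get in a topologically nontrivial $p$-parameter family of regions leads to the {\bf $p$-width} $\omega_p$. These numbers form the {\bf volume spectrum} \cite{Gro88,Gut09,LMN18}.

Chodosh and Mantoulidis \cite{CM23} proved that each width of a closed surface is a sum of lengths of closed geodesics. Deciding which geodesics occur is a separate problem. It was solved for the round sphere in \cite{CM23}, for the round projective plane and hemisphere by Marx-Kuo \cite{MK25,MK26}, and for flat tori and their finite quotients by Sun \cite{Sun26}. For hyperbolic surfaces, Lima \cite{Lim25} described the geodesics that realize $\omega_1$ and computed $\omega_1$ for the Bolza surface. Here we treat all $p$ on all closed orientable surfaces without conjugate points, and we show that this is exactly the class of metrics for which the formula holds.

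Throughout, $M$ is a closed connected oriented surface of genus at least one, and $g$ is a smooth Riemannian metric. Let $\cZ$ be the space of mod $2$ boundaries of sets of finite perimeter, with the flat topology. The sets themselves form a double cover of $\cZ$, with class $\lambda\in H^1(\cZ;\Z_2)$; see \cite{MN21}. A continuous map $\Phi$ from a finite complex to $\cZ$ is a $p$-sweepout if $(\Phi^*\lambda)^p\ne0$ and its mass does not concentrate at points. Then $\omega_p(g)$ is the infimum, over $p$-sweepouts, of the supremum of the lengths of the slices.

For a finite family $D$ of closed curves, let $\ell_g(D)$ be the infimum of the total length in its free homotopy class. The function $\ell_g$ is the {\bf marked length spectrum}. We define numbers $W_p(g)$ that depend only on $\ell_g$.

If $M$ is a torus, put $\Lambda=H_1(M;\Z)$ and let $\Per_g$ denote perimeter in the stable norm of $g$ on $H_1(M;\R)$. Set
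\begin{equation}\label{eq:torus}
W_p(g)=\tfrac12\min\left\{\Per_g(K):
\begin{array}{l}
K=-K\text{ is a convex lattice polygon},\\
\#(K\cap\Lambda)\ge p+1
\end{array}\right\},
\end{equation}
where segments count as polygons.

In higher genus we use diagrams in place of polygons. A {\bf diagram} is a finite, possibly empty, family of unoriented immersed closed curves whose only singularities are transverse double points, together with a checkerboard coloring of the complement. It is {\bf reduced} if no component is null-homotopic and no homotopy lowers the number of crossings. We identify reduced diagrams that differ by isotopies and {\bf triangle moves}, in which a strand slides across a crossing. Let $\cC_k$ be the $\Z_2$-vector space with basis the reduced diagrams with $k$ crossings, and let $\tau$ exchange the two colors.

Each crossing can be smoothed in two ways. For a reduced diagram $D$ with $k$ crossings, let $\partial D\in\cC_{k-1}$ be the sum of these $2k$ smoothings. Here a smoothing is discarded if a homotopy lowers its number of crossings; otherwise its null-homotopic components are erased. A {\bf $p$-tower} is a sequence $c_k\in\cC_k$, $0\le k\le p$, such that
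\begin{equation}\label{eq:tower}
c_0\text{ has an odd number of terms},\qquad \partial c_k=(1+\tau)c_{k-1}\quad(1\le k\le p).
\end{equation}
If the genus is at least two, set
\begin{equation}\label{eq:higher}
W_p(g)=\min_{p\text{-towers}}\ \max\{\ell_g(D):D\text{ is a term of some }c_k\}.
\end{equation}

\begin{theorem}\label{thm:main}
Let $g$ be a Riemannian metric on a closed connected orientable surface of genus at least one.
\begin{enumerate}[label=(\roman*)]
\item For every $p\ge1$ we have $\omega_p(g)\ge W_p(g)$.
\item If $g$ has no conjugate points, then $\omega_p(g)=W_p(g)$ for every $p\ge1$.
\item If $g$ has conjugate points, then there is $c>0$ such that $\omega_p(g)\ge W_p(g)+c\sqrt p$ for all large $p$.
\end{enumerate}
\end{theorem}

A torus without conjugate points is flat \cite{Hop48}. The genus one case of (ii) is therefore \cite[Theorem 1.1]{Sun26}, which we quote and do not reprove. We do not treat nonorientable surfaces, because our analysis of multiple curves uses that every curve is two-sided.

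Formula \eqref{eq:higher} is effective. Only finitely many reduced diagrams have $\ell_g(D)\le L$, and Lemma \ref{lem:basis} lists them. Whether $W_p(g)\le L$ is thus decided by the finite system \eqref{eq:tower} of linear equations over $\Z_2$. For example, $W_1(g)\le L$ means that some diagram without crossings can be joined to its color reversal by a sequence of surgeries, each passing through a reduced diagram $D$ with one crossing and $\ell_g(D)\le L$.

\subsection{Idea of the proof}
The complex $(\cC,\partial)$ can be presented by local relations, and its version in a disk has the homology of a point. After discretization, nearby slices of a sweepout differ only in a few small disks. Acyclic carriers then turn a $p$-sweepout into a $p$-tower, which gives the lower bound.

For the upper bound we would like to replace each diagram of a tower by geodesics. The difficulty is that the geodesics of a diagram are far from those of its smoothings. We therefore puncture $M$ along a fine finite set. Shortest curves now catch on the punctures, and a tower in the punctured surface does give a sweepout. The main step shows that filling in the punctures does not change the homology of the complex at any length level. In other words, the diagrams that catch on a puncture cancel. The basic reason is a parity observation: among an even number of rays from a point, no two opposite, there are two consecutive rays with no opposite of a ray between them.

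Our local relations are an unoriented form of those of the strands algebra \cite{LOT18}; compare the nil-Brauer category \cite{BWW24}. The cancellation of repeated words in Section \ref{SS:acyclic} is modeled on Sherman's identity for the Ising model \cite{She60}. The resemblance between Sun's formula and Hutchings's formula for the ECH capacities of disk bundles over flat tori \cite{Hut11} suggested looking for a chain complex of closed geodesics.

\subsection{Applications}
By Theorem \ref{thm:main}(ii), each $\omega_p$ is locally on Teichm\"uller space a minimum of maxima of finitely many geodesic length functions. Since $W_p$ is monotone in $\ell_g$, we also get a comparison theorem.

\begin{corollary}\label{cor:compare}
Let $g_0$ have no conjugate points, and let $g$ be any metric with $\ell_g\ge\ell_{g_0}$. Then $\omega_p(g)\ge\omega_p(g_0)$ for every $p$. Moreover $\area(g)\ge\area(g_0)$, with strict inequality if $g$ has conjugate points.
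\end{corollary}

Indeed, $\omega_p(g)\ge W_p(g)\ge W_p(g_0)=\omega_p(g_0)$. The assertions about area follow from Theorem \ref{thm:main}(iii) and the Weyl law \cite{LMN18,CM23},
\begin{equation}\label{eq:weyl}
\lim_{p\to\infty}p^{-1/2}\omega_p(g)=\sqrt{\pi\area(g)}.
\end{equation}
The area inequality is due to Burago and Ivanov \cite{BI95} for tori, and to Croke and Dairbekov \cite{CD04} for two negatively curved metrics. Cossarini and Sabourau \cite{CS26} proved it when $g_0$ is Anosov, also for Finsler metrics. Corollary \ref{cor:compare} shows that it holds one width at a time. In the opposite direction, Marques, Neves and Sun \cite{MNS26} recover the stable norm of a torus from the widths of its finite covers.

\subsection{Organization of the paper}
Section \ref{S:prelim} sets up diagrams and discrete sweepouts. Section \ref{S:upper} proves the upper bound, assuming a proposition on punctures that is proved in Section \ref{S:fill}. Section \ref{S:lower} proves the lower bound, and Section \ref{S:conj} proves part (iii).

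\section{Diagrams and discrete sweepouts}\label{S:prelim}

\subsection{Towers}
All chains have coefficients in $\Z_2$. Let $A$ be a nonnegatively graded complex of free $\Z_2[\tau]/(\tau^2-1)$-modules with a $\tau$-invariant augmentation $\varepsilon$. Towers in $A$ are defined as in \eqref{eq:tower}, with $\varepsilon(c_0)=1$. Put $\overline A=A/(1+\tau)A$, and let $\beta$ be the connecting homomorphism of
\[
0\to\overline A\xrightarrow{1+\tau}A\to\overline A\to0.
\]

\begin{lemma}\label{lem:tower}
The complex $A$ has a $p$-tower if and only if $\varepsilon\beta^p\ne0$ on $H_p(\overline A)$. In particular:
\begin{enumerate}[label=(\roman*)]
\item Let $A\to B$ be an equivariant chain map that preserves $\varepsilon$. If $A$ has a $p$-tower, so does $B$. The converse holds if $\overline A\to\overline B$ is an isomorphism on homology.
\item A double cover of a finite cell complex, with class $w$, carries a cellular $p$-tower if and only if $w^p\ne0$.
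\end{enumerate}
\end{lemma}

\begin{proof}
In a tower, $\beta[\bar c_k]=[\bar c_{k-1}]$. Conversely, lift a $p$-cycle of $\overline A$ to $c_p$ and solve successively for $c_{p-1},\dots,c_0$. Part (i) follows by naturality. In (ii), $\beta$ is the cap product with $w$.
\end{proof}

\subsection{Local relations}
In this subsection the genus is at least two. Let $P\subset M$ be a finite set of {\bf punctures}, and put $S=M\setminus P$. A region is {\bf empty} if its interior meets neither $P$ nor the diagram. Let $\cC(P)$ be spanned by the isotopy classes of all diagrams in $S$, modulo the following relations.
\begin{enumerate}[label=(\alph*)]
\item A circle bounding an empty disk may be erased.
\item A diagram with an empty monogon or an empty bigon is zero.
\item A triangle move may be made across an empty triangle.
\item Inside a disk that contains exactly one puncture and whose boundary misses the diagram, the diagram may be isotoped across the puncture.
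\end{enumerate}
Colors are kept outside the disk in which a relation is applied. Grade by the number of crossings, let $\partial$ be the sum of all smoothings of one crossing, and let $\varepsilon=1$ on diagrams without crossings. Clearly $\partial^2=0$ and $\varepsilon\partial=0$.

The operator $\partial$ respects the relations. This is clear for (a) and (d). The two smoothings of a monogon cancel by (a). Of the four smoothings of a bigon, two contain a monogon and the other two are isotopic. Of the six smoothings of a triangle, three contain a bigon, and the other three are the same up to isotopy before and after the move.

A curve is {\bf essential} if it is neither null-homotopic in $S$ nor homotopic into a puncture. A diagram in $S$ is {\bf reduced} if its components are essential and it has the least number of crossings in its homotopy class.

For $J\subset\{1,\dots,m-1\}$, let $b(m,J)$ be the closed braid diagram on $m$ strands in an annulus with one crossing between positions $j$ and $j+1$ for each $j\in J$. It is unique up to isotopy. Its components are disjoint, and their winding numbers, listed from one side of the annulus to the other, determine $J$. Fix a complete hyperbolic metric on $S$ with funnels at the punctures. A {\bf cable} is obtained from finitely many distinct primitive closed geodesics $c$ by replacing each with some $b(m_c,J_c)$ in a thin immersed annulus.

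Recall the usual count of crossings. Lifts to the universal cover with linked endpoints must cross, and the $k$th power of a primitive curve has at least $k-1$ further crossings, which are seen in the annular cover of that curve. A cable has no other crossings. Thus a diagram is minimally crossing exactly when it has only these forced crossings.

\begin{lemma}\label{lem:basis}
The reduced diagrams, up to isotopy and triangle moves, form a basis of $\cC(P)$, on which $\tau$ acts freely. Each is equivalent to a cable, and up to coloring they are classified by the data $(m_c,J_c)$. In particular $\cC(\emptyset)=\cC$.
\end{lemma}

\begin{proof}
Take a minimally crossing diagram without null-homotopic components and apply the curve shortening flow; compare \cite{HS94}. Each component lifts to an embedded curve in the annular cover defined by its class, so it converges smoothly to a geodesic \cite{Gra89}. A tangency would lower the number of crossings \cite{Ang91}, so none occurs. After a perturbation, the diagram changes only by triangle moves. It ends as a union of closed braids around geodesics, which by minimality have the form $b(m_c,J_c)$. Two cables with the same data are related by an isotopy inside the annuli, hence by triangle moves in $S$. Conversely, triangle moves preserve the order of the disjoint closed lifts in the annular cover of $c$, so they preserve $J_c$.

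By the theorem of de Graaf and Schrijver \cite{dGS97}, any system of closed curves can be made minimally crossing by isotopies, triangle moves, and removals of empty monogons and bigons. Hence a diagram that is not minimally crossing is zero. In a minimally crossing diagram, the null-homotopic components have no crossings and are erased by (a). In a cable, the components homotopic into punctures lie in disks as in (d), so they can be made null-homotopic. Thus the reduced diagrams span.

To see that they are independent, send a diagram to its essential part if that part is reduced and contains all the crossings, and to zero otherwise. This rule respects (a)--(d).

Finally, a homotopy from a family of essential curves to itself sweeps out tori, since no such curve is homotopic to its reverse. Maps from tori to $M$ have degree zero. A generic point is therefore crossed an even number of times and keeps its color, so $\tau$ acts freely.
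\end{proof}

Let $U$ be a closed disk whose boundary is colored with $2n$ changes of color. Diagrams of arcs and closed curves in $U$ that extend this coloring, modulo (a)--(c), form a complex $\cC_U$.

\begin{lemma}\label{lem:disk}
The augmentation induces an isomorphism $H_*(\cC_U)\cong\Z_2$.
\end{lemma}

\begin{proof}
For $n=0$ we have $\cC_U=\Z_2$ by \cite{dGS97}. For $n\ge1$, choose two adjacent endpoints. Let $a$ be the chain map that joins them, with values in the complex for $2n-2$ endpoints. Let $b$ be the chain map in the other direction that adds a small arc between them. Then $ab=1$ by (a). If $h$ inserts a crossing between the two strands next to the boundary, then $\partial h+h\partial=1+ba$. So $a$ is a homotopy equivalence, and we conclude by induction.
\end{proof}

\subsection{Discrete sweepouts}\label{SS:discrete}
For use in Section \ref{S:conj}, we measure lengths and perimeters here with a smooth reversible Finsler metric $\varphi$. The quantities $\omega_p(\varphi)$, $\ell_\varphi$ and $W_p(\varphi)$ are defined as before. Geodesics, balls and areas still refer to $g$, and $C$ denotes constants that depend only on $g$ and $\varphi$. For small $\rho$, fix a geodesic triangulation $\cT_\rho$ whose triangles have diameters in $[\rho/C,\rho]$ and angles at least $1/C$.

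\begin{definition}
A {\bf $(p,L,\delta)$-family} consists of a finite $p$-dimensional simplicial complex $X$ with a free involution $\tau$, carrying a $p$-tower, and sets $E_v\subset M$ indexed by its vertices. We require that $E_{\tau v}=M\setminus E_v$, that $\Per(E_v)<L$, and that $\area(E_v\triangle E_w)<\delta$ for adjacent $v,w$.
\end{definition}

If $\omega_p(\varphi)<L$, such families exist for every $\delta>0$. Indeed, pull back the double cover of $\cZ$ by a sweepout, subdivide finely, and take the $p$-skeleton.

By approximation, we may always assume that each $E_v$ is bounded by finitely many geodesic arcs. Cut each triangle of $\cT_\rho$ along the chords that extend the arcs meeting it. We call the resulting convex polygons {\bf cells}, and their sides form a graph $\Gamma$. The number of edges of $\Gamma$ in a triangle is bounded independently of $\rho$. Constants in $O(\rho)$ may depend on the family and on $p$.

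Identify unions of cells with the vertices of the cube $[-1,1]^{\{\text{cells}\}}$, so that taking complements is the antipodal map. The {\bf free cells} of a face are those whose coordinates vary on it. Let $Q(L)$ be the union of the faces of dimension at most $p$ all of whose vertices have perimeter less than $L$.

The next proof combines the fact that a set of small area has small width \cite{Gut07} with a cut-and-paste argument of the kind used in \cite{CL20}.

\begin{lemma}\label{lem:cube}
Given $p$ and $\eta>0$, there is $\delta>0$ such that, for every $(p,L,\delta)$-family and all sufficiently small $\rho$, the complex $Q(L+\eta)$ carries a $p$-tower.
\end{lemma}

\begin{proof}
For a simplex $s$ of $X$, let $G_s$ be the union of the closed cells on which the sets $E_v$, $v\in s$, do not all agree. Its area is less than $p\delta$. We claim that the cells of $M$ can be ordered so that every initial union $M_t$ satisfies
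\begin{equation}\label{eq:thin}
\operatorname{length}(\partial M_t\cap G_s)\le\eta/(2p).
\end{equation}

Cover $M$ by balls $B(x_i,r)$, $1\le i\le m$, with $r$ small. For $u\le3r$, let $V_i(u)$ be the union of the triangles contained in $B(x_i,u)$. For small $\rho$, the edges of $\cT_\rho$ that meet $G_s$ have total length at most $Cp\delta/\rho$. Each lies in $\partial V_i(u)$ for a set of $u$ of measure at most $C\rho$. Hence, for some $r_i\in[2r,3r]$, the length of $\partial V_i(r_i)\cap G_s$ is at most $Cp\delta/r$.

Add the triangles of $V_1(r_1)$ in the order in which they enter $V_1(u)$, then the new triangles of $V_2(r_2)$, and so on, each one cell by cell. The edges within distance $\rho$ of a circle of radius at most $3r$ have total length at most $Cr$. So the left side of \eqref{eq:thin} is at most $Cr+Cmp\delta/r+O(\rho)$. Choosing $r$, then $\delta$, then $\rho$ proves the claim.

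Let $Q_s$ be the smallest face of the cube that contains all $E_v$ with $v\in s$, and let $E_*$ be a vertex of $Q_s$ of least perimeter. For a vertex $E$ of $Q_s$, put
\[
E^t=(E_*\cap M_t)\cup(E\setminus M_t),\qquad \widehat E^t=(E\cap M_t)\cup(E_*\setminus M_t).
\]
Both are vertices of $Q_s$. Counting edge by edge and using \eqref{eq:thin}, we get
\[
\Per(E^t)+\Per(\widehat E^t)\le\Per(E)+\Per(E_*)+\eta/p.
\]
Hence $\Per(E^t)\le\Per(E)+\eta/p$.

We now map each $k$-simplex $s$ into the $k$-skeleton of $Q_s\cap Q(L+k\eta/p)$, starting with $v\mapsto E_v$. Given the map on $\partial s$, contract it by moving the coordinates to those of $E_*$ one at a time, in the order above. By the last inequality, this extends the map over $s$. Do this for one simplex of each pair $s,\tau s$, and extend equivariantly. Lemma \ref{lem:tower}(i) finishes the proof.
\end{proof}

A family of cycles is {\bf $\bF$-continuous} if it is continuous both in the flat topology and as a family of varifolds.

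\begin{lemma}\label{lem:realize}
If $Q(L)$ carries a $p$-tower, then there is an $\bF$-continuous $p$-sweepout whose slices are finite graphs of length at most $L+O(\rho)$.
\end{lemma}

\begin{proof}
We extend the sets given at the vertices to an equivariant family $E(x)$, $x\in Q(L)$, one face at a time. For one face $\sigma$ of each antipodal pair, choose an interior point in each free cell, different from all points chosen before. View $\sigma$ as a cone over $\partial\sigma$. Along the ray from $x\in\partial\sigma$, add to $E(x)$ the part of each free cell within distance $u$ of its chosen point, for $0\le u\le2\rho$. The final set does not depend on $x$. On $\tau\sigma$, take complements.

Each $\partial E(x)$ is contained in the union of the boundary of a vertex, the boundaries of at most $p$ cells, and at most $p^2$ circles of radius at most $2\rho$. This gives the length bound and excludes concentration of mass. The circles meet each other and $\Gamma$ in finite sets, so the slices are finite graphs and vary continuously as varifolds. By Lemma \ref{lem:tower}(ii), the induced map $Q(L)/\tau\to\cZ$ is a $p$-sweepout.
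\end{proof}

\section{The upper bound in the main theorem}\label{S:upper}

In this section and the next, the genus is at least two and $g$ has no conjugate points. All lengths refer to $g$.

\begin{theorem}\label{thm:upper}
If $\cC$ has a $p$-tower whose terms satisfy $\ell_g\le L$, then $\omega_p(g)\le L$.
\end{theorem}

Let $P$ be the vertex set of $\cT_\rho$, and let $\ell_P(D)$ be the infimum of length in the homotopy class of $D$ in $S=M\setminus P$. Let $\cC(P)^L$ and $\cC^L$ be spanned by the basis elements with $\ell_P\le L$ and $\ell_g\le L$, respectively. Forgetting the punctures gives an equivariant chain map $\iota:\cC(P)\to\cC$.

\begin{proposition}\label{prop:fill}
The spaces $\cC(P)^L$ and $\cC^L$ are subcomplexes, and the map $\iota:\overline{\cC(P)^L}\to\overline{\cC^L}$ is an isomorphism on homology. Each basis element $D$ of $\cC(P)$ is represented by reduced diagrams of length arbitrarily close to $\ell_P(D)$.
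\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Fix $\eta\in(0,1)$, and take $\delta$ from Lemma \ref{lem:cube}. By Proposition \ref{prop:fill} and Lemma \ref{lem:tower}, there is a $p$-tower in $\cC(P)^L$. Represent each basis element $D$ of $\cC(P)^L$ by a reduced diagram of length less than $L+\eta$, using the same curves for $\tau D$. Let $E_D$ be its black region.

Let $D'$ be a term of $\partial D$. A smoothing creates at most two inessential circles, so $D$ and $D'$ give the same color to all but at most two punctures. Hence $E_D$ and $E_{D'}$ agree on each triangle that misses both diagrams. An essential curve has length at least $\rho/C$, so the two diagrams meet at most $C(L+1)/\rho$ triangles. Thus
\begin{equation}\label{eq:close}
\area(E_D\triangle E_{D'})\le C(L+1)\rho.
\end{equation}

Consider the finitely many basis elements that can be reached from the terms of the tower and their color reversals by passing repeatedly to a term of $\partial$. For each such $D$, let $\Delta_D$ be the full simplex on the elements reachable from $D$, including $D$. Let $X$ be the union of these simplices. By \eqref{eq:close}, the sets at adjacent vertices differ by area at most $2pC(L+1)\rho$. For small $\rho$, this is less than $\delta$ and than $\area(M)$. In particular $\tau$ acts freely on $X$.

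The $\Delta_D$ are acyclic carriers. By induction on the degree, there is an equivariant chain map that preserves $\varepsilon$ and sends $D$ to a chain in $\Delta_D$. So the $p$-skeleton of $X$, with the sets $E_D$, is a $(p,L+\eta,\delta)$-family. Lemmas \ref{lem:cube} and \ref{lem:realize}, applied with finer and finer triangulations, give $\omega_p(g)\le L+2\eta$.
\end{proof}

\section{Filling in the punctures}\label{S:fill}

This section proves Proposition \ref{prop:fill}. We describe the shortest curves in $S$, filter the complex by the geodesic arcs that they use, and show that every graded piece containing such an arc is acyclic.

\subsection{Taut lines}
Let $\tM$ be the universal cover of $M$. Its exponential maps are diffeomorphisms. An {\bf axis} is a geodesic of $\tM$ invariant under a nontrivial deck transformation, and axes of the same transformation are {\bf parallel}. Since the genus is at least two, the axes of a given transformation lie in a strip of bounded width.

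Let $Y$ be the metric completion of the universal cover of $S$. It consists of lifts of the triangles of $\cT_\rho$, glued in the pattern of a trivalent tree, and it maps to $\tM$. The directions at a vertex of $Y$ form a line $\R$, parametrized by angle. A path in $Y$ is {\bf taut} if it is geodesic away from the vertices and makes an angle of at least $\pi$ at each vertex that it passes. Shortest paths exist and are taut. Each essential class is represented by a closed curve whose lifts are taut lines: minimize length in the cyclic chain of triangles that the class must cross.

\begin{lemma}\label{lem:taut}
\begin{enumerate}[label=(\roman*)]
\item A taut path is injective and is determined by its endpoints. Hence taut paths minimize length, and two taut lines meet in a connected set.
\item Let two distinct taut lines be invariant under a deck transformation $\gamma\ne1$. Then they bound a strip foliated by $\gamma$-invariant taut lines, and all of these, including the two boundary lines, map to geodesics of $\tM$. Likewise, the strip between two parallel axes in $\tM$ is foliated by axes.
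\end{enumerate}
\end{lemma}

\begin{proof}
(i) Otherwise one or two taut paths form a simple closed curve. It bounds a disk $\Delta\subset Y$ with no vertex in its interior, whose interior angles are at least $\pi$ except perhaps at two points. Let $x,y\in\tM$ be the images of these points. Choose a ball about $x$ that contains the image of $\Delta$, and a point $o$ outside the ball on a geodesic through $x$ and $y$. The polar angle $\theta$ about $o$ has a smooth branch on the ball. It has no critical points, its level sets are geodesics, and $\theta(x)=\theta(y)$.

On $\Delta$, the function $\theta$ has an extreme value different from $\theta(x)$. Among the points where it is attained, take one farthest from $o$. This is neither an interior point nor a boundary point with angle greater than $\pi$. If the angle is $\pi$, the boundary follows the level set in both directions, and the point is not farthest. This is a contradiction.

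(ii) By (i), the lines are disjoint and $\gamma$ translates both by the same length $l=\min_x d(x,\gamma x)$. They bound a strip with compact quotient and no interior vertex. Suppose that the maximum of $d(x,\gamma x)$ on the strip exceeds $l$. It is then attained at an interior point $x$. Since shortest paths are unique, the function is differentiable at $x$, and the first variation formula shows that the translates of $[x,\gamma x]$ join without an angle. They form a taut line, so $d(x,\gamma x)=l$, a contradiction.

Thus every point of the strip lies on an invariant taut line. These lines are disjoint by (i). The interior ones avoid the vertices, and the boundary lines are their limits. The same proof works in $\tM$.
\end{proof}

Note that a taut line invariant under $\gamma^k$ is invariant under $\gamma$. Otherwise $\gamma$ would move it to one side of itself, and so would $\gamma^k$.

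\subsection{Normal forms and drawings}
We must allow for collinear punctures and for strips of closed geodesics. Choose a side of each geodesic of $\tM$ and call it the {\bf right} side. We do this invariantly under $\pi_1(M)$ and coherently for parallel axes, which is possible because $M$ is oriented.

A taut line that makes the angle $\pi$ at a vertex follows a geodesic, and passes either to the right or to the left of the puncture. A passage through a vertex is a {\bf corner} unless the angle is $\pi$ and the line passes to the right. A {\bf segment} is a geodesic arc in $M$ with ends in $P$, understood to pass to the right of any punctures in its interior. A closed taut curve with corners is a cyclic {\bf word} of segments, with a signed angle recorded at each corner.

By Lemma \ref{lem:taut}(ii), an essential class has either a unique taut representative or a strip of them. Its {\bf normal form} is the unique or the rightmost one. A closed taut curve with a corner is always a normal form, since a strip could only lie on its left. A closed taut curve without corners is a normal form exactly when it is the rightmost closed geodesic of its class in $M$. We then call it {\bf free}.

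The {\bf net} $N(D)$ of a basis element $D$ is the multiset of segments and primitive free geodesics traversed by the normal forms of its components. Its total length is $\ell_P(D)$. Only finitely many nets have length at most $L$, and we consider only these.

Fix a small $\epsilon>0$. Bend each segment of length $a$ by pushing its point at distance $t$ from an end to the right by $\epsilon t(a-t)$. Push each free geodesic to the right by $\sqrt\epsilon$. The direction of a bent segment at one of its ends is a {\bf leg}. Different ends have different legs, and no two legs at a puncture are opposite. A turn between two legs is {\bf long} if its angle in $Y$ exceeds $\pi$. By construction, the long turns are exactly the corners.

\begin{lemma}\label{lem:bent}
After bending, lifts of normal forms are embedded. Two distinct ones are disjoint, or cross transversally at one point, or meet exactly in a common subword, which may be a single corner.
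\end{lemma}

\begin{proof}
For small $\epsilon$, bent lines can meet only near points where the unbent lines meet. This gives the first claim. Two unbent lines meet in a connected set $I$. If $I$ is nonempty and contains no vertex, it is a transverse crossing.

Suppose that one line passes a vertex of $I$ without a corner, while the other has a corner there. The first then goes around the vertex through an interval of directions of length $\pi$, and at most one leg of the corner lies in this interval. If $I$ is just this vertex, there is at most one crossing. The same is true if neither line has a corner there. If $I$ has positive length, the leg along $I$ is the one in the interval, so the other leg produces no intersection.

The two lines have the same corners in the interior of $I$. Apart from common segments, $I$ therefore consists of at most two pieces, each inside one segment or free geodesic of each line. Along such a piece, a pushed free geodesic misses a bent segment. Two bent segments are parabolas with the same leading coefficient, so they meet at most once. If the lines have a common corner, each piece starts at one, and that is where the parabolas meet. Otherwise there is only one piece.
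\end{proof}

Given a net $N$, form a surface $R_N$ from a tiny punctured disk around each puncture, a thin band along each distinct bent segment, and a thin annulus along each distinct pushed free geodesic. It is immersed in $S$, with bands and annuli crossing transversally.

The normal forms of a basis element $D$ with net $N$ define curves in $R_N$ that never turn back along a band. Put them in minimal position in $R_N$, with the sets $J_c$ of $D$, and with parallel strands running through the bands as the words prescribe. One can do this by cabling geodesics of a hyperbolic metric on $R_N$. Inside each punctured disk, draw the arcs so that they lift to semicircles in the universal cover, a half-plane; this adds no crossings. We call the image in $S$ a {\bf drawing} of $D$.

By Lemma \ref{lem:bent}, two lifts with different taut lines cross at most once, and lifts with the same taut line cross as in $b(m_c,J_c)$. So the drawing is reduced, and it represents $D$ by Lemma \ref{lem:basis}. Its length can be made arbitrarily close to $\ell_P(D)$. It has three kinds of crossings:
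\begin{itemize}
\item {\bf band crossings}, which come from the immersion of $R_N$, and whose number depends only on $N$;
\item crossings of {\bf depth} $j\ge0$, between distinct lines whose common subword has $j$ segments;
\item {\bf cable crossings}, which are those of the braids $b(m_c,J_c)$.
\end{itemize}
Lines sharing only a corner cross exactly when their pairs of legs are linked in $\R$. Lines sharing $j\ge1$ segments cross exactly when they enter and leave the common subword in opposite transverse orders.

\subsection{The filtration by nets}
For a segment $e$ on an axis, let $r(e)$ be the number of parallel axes that contain punctures and lie on or to the right of that axis. For other segments, let $r(e)=1$. Order the triples
\[
\kappa(N)=\Bigl(\operatorname{length}(N),\ \sum_e r(e)|e|,\ -\sum_e|e|^2\Bigr)
\]
lexicographically. The sums run over the segments of $N$, with multiplicity. We call the second entry the {\bf weight}.

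\begin{lemma}\label{lem:filter}
Let a basis element $D'$ be obtained by smoothing one crossing of a drawing of $D$. If the crossing is not a band crossing and all turns created by the smoothing are long, then $N(D')=N(D)$. Otherwise $\kappa(N(D'))<\kappa(N(D))$.
\end{lemma}

\begin{proof}
Turning back along a band or annulus counts as a turn of angle zero. In the first case the new curves are normal forms with the same segments, so the net is unchanged.

In general, letting $\epsilon$ and the disks shrink gives closed polygons of total length $\ell_P(D)$ that represent the smoothing. If they have an angle less than $\pi$, they can be shortened and the length drops. This happens at every band crossing whose underlying geodesics are transverse. Two possibilities remain.

First, the smoothing may create turns of angle $\pi$ that pass to the right of a puncture. Then some segments merge. Second, the crossing may be between bent segments $[a,c]$ and $[b,d]$ on one geodesic, which forces $a<b<c<d$ up to symmetry. The smoothing that does not turn back replaces them by $[a,d]$ and $[b,c]$. If they are two lifts of the same strand, it splits off a closed curve without corners instead.

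In both cases the new curves run along the same geodesics as before. If a new curve has no corners, its normal form is free or lies on an axis farther to the right, so the weight drops. Otherwise the weight is unchanged and $\sum|e|^2$ increases.
\end{proof}

In particular $\cC(P)^L$ is a subcomplex. From now on we forget the colors. Filtering $\overline{\cC(P)^L}$ by $\kappa$, we obtain a direct sum of complexes $K(N)$, one for each net that is null-homologous mod $2$ in $M$. The basis of $K(N)$ consists of all uncolored reduced diagrams with net $N$.

\subsection{Cancellation}\label{SS:acyclic}

\begin{proposition}\label{prop:acyclic}
If $N$ contains a segment, then $H_*(K(N))=0$.
\end{proposition}

We use the following observation. Suppose that the basis of a complex $K$ is divided into pairs $(D,D^+)$ of a lower and an upper element, and that
\begin{equation}\label{eq:match}
\partial D^+=D+(\text{upper elements}).
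\end{equation}
If $V$ is the span of the upper elements, then $\partial$ is injective on $V$ and $K=V\oplus\partial V$. Hence $H_*(K)=0$.

\begin{proof}
{\bf Case 1: nothing in $N$ is repeated.} A basis element is then a choice, at each puncture, of a $2\pi$-periodic pairing of the lifted legs in which every pair is long. Its number of crossings is a constant plus the number of linked pairs of pairs, counted up to translation.

Choose a puncture with $2n>0$ legs. We claim that two consecutive legs have no opposite of a leg between them. Otherwise the $2n$ legs and their $2n$ opposites alternate around the circle. The antipodal map shifts these $4n$ directions by $2n$ places. Since $2n$ is even, it sends legs to legs, a contradiction.

Let $\theta_1<\theta_2$ be consecutive lifts of these two legs. Then $\theta_2-\theta_1<\pi$. Exchange $\theta_1+2\pi k$ with $\theta_2+2\pi k$ for all $k$. If $\theta$ is a lift of another leg, then $\theta\pm\pi\notin[\theta_1,\theta_2]$, so $(\theta_1,\theta)$ is long if and only if $(\theta_2,\theta)$ is. The pairs $(\theta_1,\theta_2+2\pi k)$ and $(\theta_2,\theta_1+2\pi k)$ are long exactly when $k\ne0$. So the exchange is an involution of the basis. Up to translation, it changes the linking of the pair containing $\theta_1$ with the pair containing $\theta_2$, and no other linking. Thus it matches each basis element with one that has exactly one crossing more or fewer.

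Let $(D,D^+)$ be a matched pair, where $D^+$ has more crossings. We get a reduced diagram for $D^+$ from a drawing of $D$ by inserting a crossing between the two legs at the edge of the disk. The proof of Lemma \ref{lem:filter} applies to this diagram too. One smoothing of the new crossing gives $D$. The other contains the turn $(\theta_1,\theta_2)$, which is not long. If smoothing another crossing gives a basis element of $K(N)$, then undoing the inserted crossing draws its partner with fewer crossings, so that element is upper. This proves \eqref{eq:match}.

\medskip
{\bf Case 2: something in $N$ is repeated.} Let $n_k(D)$ be the multiset of subwords with $k$ segments in the cyclic words of $D$. Words are read periodically, include the angles between their segments, and are taken up to reversal. No word equals its own reversal, and $n_{k+1}$ determines $n_k$. The number $x_j$ of crossings of depth $j$ is a function of $n_{j+2}$.

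We claim that a smoothing of depth $j$ that preserves the net also preserves $n_{j+1}$ and strictly lowers $x_j$. For $j=0$, draw the turns as semicircles between their legs, so that only the $x_0$ linked pairs cross. After the smoothing, the new turns are drawn with fewer crossings, so $x_0$ drops.

For $j\ge1$, view the curves as closed walks in the graph whose vertices are the words with $j$ segments and whose edges are the members of $n_{j+1}$. The crossing is a pair of passages through a vertex $u$ that enter and leave in opposite orders. One smoothing turns back along $u$. The other exchanges the continuations of the two passages. This keeps the edges of the graph and lowers the number of inverted pairs at $u$, proving the claim. A cable smoothing that preserves the net preserves every $n_k$.

Let $K(n_k)$ be spanned by the basis elements of $K(N)$ with given $n_k$, and keep the terms of the differential that preserve $n_k$. Then $K(n_1)=K(N)$. By the claim and induction, $K(n_k)$ is a complex filtered by the nonnegative integer $x_{k-1}$, and its associated graded complex is a direct sum of complexes $K(n_{k+1})$. It is acyclic if all these summands are.

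For $k$ large in terms of the number of segments, $n_k$ determines the primitive curves $c$ and their multiplicities $m_c$, and only cable crossings contribute to the differential. So $K(n_k)$ is the tensor product over $c$ of the complexes with basis $J\subset\{1,\dots,m_c-1\}$ and
\[
\partial J=\sum_{j\in J}(J\setminus\{j\}).
\]
This is acyclic if some $m_c\ge2$, which holds if a free geodesic is repeated or if $n_k$ has a repeated word. In particular we are done if $N$ has a repeated free geodesic, and we may assume that it has none.

We prove by downward induction on $k$ that $K(n_k)$ is acyclic whenever $n_k$ has a repeated word. The case $k=1$ is what we need. For the inductive step, it remains to treat the summands $K(n_{k+1})$ in which $n_{k+1}$ has no repeated word.

In such a summand, a word $u$ of multiplicity $m_u$ in $n_k$ has $m_u$ distinct extensions at each end, and these are transversally ordered. A basis element is exactly a choice of bijection between the two sets of extensions for each $u$, that is, of permutations $w_u\in S_{m_u}$. Indeed, every such choice gives cyclic words with long turns, which are primitive and distinct, and different choices give different words. There are no cable crossings and no crossings of depth greater than $k$. The number of crossings is therefore a constant plus the total number of inversions of the $w_u$.

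The differential undoes an inverted pair, and the result survives exactly when the number of inversions drops by one. Equivalently, it deletes one letter from a reduced expression of some $w_u$ and keeps the result if it is reduced. Choose $u$ with $m_u\ge2$ and a simple transposition $s\in S_{m_u}$. Match $w_u$ with $w_us$. The longer of the two has a reduced expression ending in $s$, so \eqref{eq:match} holds.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fill}]
The drawings give the last assertion, and Lemma \ref{lem:filter} shows that $\cC(P)^L$ is a subcomplex. The basis elements of weight zero are the cables of free geodesics. Each primitive class in $M$ contains exactly one free geodesic, which is a shortest curve of that class, and geodesics in $\tM$ cross at most once. Hence $\iota$ maps these elements bijectively to the basis of $\cC$ and preserves their lengths. Since $\ell_g\le\ell_P$, it follows that $\cC^L=\iota(\cC(P)^L)$ is a subcomplex.

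Filter both uncolored complexes by length. In each graded piece of $\overline{\cC(P)^L}$, the elements of weight zero span a subcomplex by Lemma \ref{lem:filter}, and the quotient is acyclic by Proposition \ref{prop:acyclic}. The map $\iota$ sends this subcomplex isomorphically to the corresponding graded piece of $\overline{\cC^L}$. As the filtrations are finite, $\iota$ is an isomorphism on homology.
\end{proof}

\section{The lower bound in the main theorem}\label{S:lower}

We return to an arbitrary metric and to the notation of Section \ref{SS:discrete}.

\begin{theorem}\label{thm:lower}
For every smooth reversible Finsler metric $\varphi$ on $M$ and every $p\ge1$, we have $W_p(\varphi)\le\omega_p(\varphi)$. In particular, $\cC$ has $p$-towers when the genus is at least two.
\end{theorem}

\begin{proof}
Let $L>\omega_p(\varphi)$. By Lemma \ref{lem:cube}, there is a family for which $Q(L)$ carries a $p$-tower for all small $\rho$.

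\medskip
{\bf Genus at least two.} Thicken $\Gamma$ to a handle decomposition of $M$ with very small $0$-handles and very thin $1$-handles. For a face $\sigma$ of $Q(L)$, take all the $0$-handles, the $2$-handles of the free cells of $\sigma$, and the $1$-handles adjacent to those cells. The components of this set have diameter $O(\rho)$. Filling in their holes gives a disjoint union of disks $U_\sigma$. We have $U_{\tau\sigma}=U_\sigma$, and $U_{\sigma'}\subset U_\sigma$ when $\sigma'\subset\sigma$.

Outside $U_\sigma$, all vertices of $\sigma$ give the same coloring, bounded by disjoint arcs. Let $A_\sigma$ be the tensor product of the complexes $\cC_U$ over the disks of $U_\sigma$, with the resulting boundary colors. By Lemma \ref{lem:disk}, it has the homology of a point. Gluing in the fixed arcs gives compatible chain maps
\[
A_{\sigma'}\to A_\sigma\to\cC\qquad(\sigma'\subset\sigma).
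\]
By induction on the dimension, we can choose $a_\sigma\in A_\sigma$ of degree $\dim\sigma$ such that $\varepsilon(a_\sigma)=1$ for vertices, and such that otherwise $\partial a_\sigma$ is the sum of the images of $a_{\sigma'}$ over the facets of $\sigma$. We may take $a_{\tau\sigma}=\tau a_\sigma$. This defines an equivariant chain map from the chains of $Q(L)$ to $\cC$, and hence a $p$-tower in $\cC$.

To estimate its terms, replace each arc inside $U_\sigma$ by a short arc with the same ends. At most $p$ disks of $U_\sigma$ are not $0$-handles. They have diameter $O(\rho)$, and their numbers of endpoints are bounded independently of $\rho$. The $0$-handles can be taken so small that together they contribute at most $\rho$. Thus every term satisfies $\ell_\varphi\le L+O(\rho)$. Letting $\rho\to0$ gives $W_p(\varphi)\le L$.

\medskip
{\bf Genus one.} Let $\Sigma\in\cZ$ be a finite graph. Let $K_\Sigma$ be the convex hull of the classes $[U]/2\in\Lambda$, where $U$ runs over the orientations of the edges that make $\Sigma$ an integral cycle. It is a symmetric lattice polygon. Sun \cite[Theorem 4.2]{Sun26} proved that every $\bF$-continuous $p$-sweepout has a slice whose polygon contains at least $p+1$ lattice points. This statement does not depend on the metric. By Lemma \ref{lem:realize}, there is therefore a finite graph $\Sigma$ of length at most $L+O(\rho)$ with $\#(K_\Sigma\cap\Lambda)\ge p+1$.

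All vertices of $\Sigma$ have even degree. By Schrijver's theorem \cite{Sch91}, its edges can be partitioned into closed curves $C_i$ with the following property. For each closed curve $c$, the least number of crossings of $\Sigma$ with a curve homotopic to $c$ and missing the vertices is the sum of the geometric intersection numbers of $c$ with the $C_i$. Hence
\[
|[U]\cdot[c]|\le\sum_i|[C_i]\cdot[c]|
\]
for every $U$ and $c$. Comparing support functions, we see that $K_\Sigma$ lies in the Minkowski sum of the segments from $-[C_i]/2$ to $[C_i]/2$. Perimeter in a normed plane is monotone under inclusion of convex sets. Writing $\|\cdot\|$ for the stable norm of $\varphi$, we obtain
\[
W_p(\varphi)\le\tfrac12\Per_\varphi(K_\Sigma)\le\sum_i\|[C_i]\|\le L+O(\rho).\qedhere
\]
\end{proof}

This proves Theorem \ref{thm:main}(i). Together with Theorem \ref{thm:upper}, and with \cite{Hop48} and \cite[Theorem 1.1]{Sun26} in genus one, it proves Theorem \ref{thm:main}(ii).

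\section{Widths of metrics with conjugate points}\label{S:conj}

If there are conjugate points, some directions are never used by shortest closed curves. We make those directions cheaper. This leaves $W_p$ unchanged but lowers the constant in the Weyl law.

\begin{lemma}\label{lem:perturb}
If $g$ has conjugate points, there is a smooth reversible Finsler metric $\varphi\le|\cdot|_g$, not equal to $|\cdot|_g$, with $\ell_\varphi=\ell_g$.
\end{lemma}

\begin{proof}
The unit vectors whose geodesics do not lift to minimizing lines in the universal cover form a nonempty symmetric open set. Let $\psi\ge0$ be a nonzero smooth even function with compact support in this set. For small $t>0$,
\[
\varphi_t(v)=\bigl(1-t\psi(v/|v|_g)\bigr)|v|_g
\]
is a reversible Finsler metric. It suffices to show that, for small $t$, no $\varphi_t$-shortest closed curve in a nontrivial class has a tangent direction in $\supp\psi$.

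Suppose that there are such curves for a sequence $t\to0$. After passing to a subsequence, their lifts converge to a $g$-geodesic with a tangent in $\supp\psi$. Each lift minimizes on intervals shorter than its period. If the periods are unbounded, the limit is a minimizing line. Otherwise the limit covers a $g$-shortest closed geodesic in a nontrivial class. On an orientable surface, such a lift is again a minimizing line \cite{Mor24,Hed32}. Both cases contradict the choice of $\psi$.
\end{proof}

We use the anisotropic Weyl law of De Rosa and Halavati \cite[Theorem 1.2]{DH26}. It assigns to each norm $\nu$ on a Euclidean plane a constant $a(\nu)$ such that, on every closed connected surface,
\begin{equation}\label{eq:aniso}
\lim_{p\to\infty}\frac{\omega_p(\varphi)^2}{p}=\int_M a(\varphi_x)^2\,dA_g.
\end{equation}
That paper uses sweepouts that are continuous in mass, which gives the same widths. Indeed, adjacent vertices of $Q(L)$ differ by a cycle of mass $O(\rho)$, so the Almgren extension \cite[Section 3]{MN17} can be used in place of Lemma \ref{lem:realize}.

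\begin{lemma}\label{lem:constant}
We have $a(\nu)\le\sqrt\pi\,\bar\nu$, where $\bar\nu$ is the mean of $\nu$ on the unit circle.
\end{lemma}

\begin{proof}
Every norm on the plane has the form $\nu(u)=\int|\det(v,u)|\,d\mu(v)$ for a positive measure $\mu$ on the unit circle. Its total mass is $\pi\bar\nu/2$. On $\R^2/\Z^2$, consider the real trigonometric polynomials $f$ with frequencies of norm at most $R$. The proof of \cite[Theorem 2.1]{Sun26} shows that the cycles $\partial\{f<0\}$ form a $p$-sweepout with $p\sim\pi R^2$. It also shows that their unit tangents $u$ satisfy $\int|\det(v,u)|\,ds\le2R$ for every unit vector $v$. Their $\nu$-lengths are therefore at most $\pi R\bar\nu$. Now apply \eqref{eq:aniso} to this torus.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
Take $\varphi$ from Lemma \ref{lem:perturb}. Then $\bar\varphi_x\le1$ everywhere, with strict inequality on a nonempty open set. Theorem \ref{thm:lower} gives $W_p(g)=W_p(\varphi)\le\omega_p(\varphi)$. By \eqref{eq:aniso} and Lemma \ref{lem:constant},
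\[
\limsup_{p\to\infty}\frac{W_p(g)^2}{p}\le\pi\int_M\bar\varphi_x^{\,2}\,dA_g<\pi\area(g).
\]
Comparison with \eqref{eq:weyl} completes the proof.
\end{proof}

\end{document}
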